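\documentclass[11pt]{report}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{df}{Definition}[section]
\newtheorem{thm}[df]{Theorem}
\newtheorem{prop}[df]{Proposition}
\newtheorem{lem}[df]{Lemma}
\newtheorem{ex}[df]{Example}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\RP}{\mathbb{RP}}
\newcommand{\CP}{\mathbb{CP}}

\title{\textbf{Positive scalar curvature on non-spin manifolds with abelian fundamental group}}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
It has been conjectured that a closed manifold of dimension at least five admits a metric of positive scalar curvature whenever its fundamental group is finite and its universal cover is not spin. For orientable manifolds this is known if the group is an elementary abelian $2$-group. For atoral manifolds it is known if the group is abelian of odd order, by Hanke's solution at odd primes of a problem of Botvinnik and Rosenberg.

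We solve that problem at the prime $2$, so that the conjecture holds for atoral orientable manifolds with any finite abelian fundamental group. We then treat non-orientable manifolds and groups with abelian Sylow subgroups. For such groups we also show that the Yamabe invariant is non-negative, with no condition on the rank.

The method is to write down generators for the homology of the classifying space and to realize them by explicit manifolds, which we identify in mod $2$ homology. The classes that lens spaces miss are realized by sphere bundles over non-orientable $2$-orbifolds.
\end{abstract}

\tableofcontents

\chapter{Introduction}

The scalar curvature of a Riemannian manifold is the trace of its Ricci tensor. We call a closed smooth manifold \emph{positive} if it has a metric whose scalar curvature is everywhere positive. Spheres of dimension at least $2$ are positive, and so are their quotients by free isometric actions.

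Two constructions produce further examples. The first is due to Gromov and Lawson \cite{GL} and to Schoen and Yau \cite{SY}.

\begin{thm}\label{surgery}
Surgery in codimension at least $3$ turns positive manifolds into positive manifolds.
\end{thm}

The second is the observation that $g\oplus\varepsilon g'$ has scalar curvature $s(g)+s(g')/\varepsilon$.

\begin{lem}\label{shrink}
Let $P$ be a closed Riemannian manifold of positive scalar curvature, and $D$ any Riemannian manifold. If a discrete group acts isometrically on both, and the action on $D\times P$ is free, proper and cocompact, then the quotient is positive. In particular, the product of $P$ with any closed manifold is positive.
\end{lem}

\section{The conjecture}

Call a closed connected manifold \emph{totally non-spin} if its universal cover is not spin. Index theory gives no known obstruction to positivity for such a manifold, and minimal hypersurfaces give none if the fundamental group is finite. This leads to the following conjecture; see \cite[Conjecture 1.9]{St}.

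\begin{quote}
\emph{Every totally non-spin manifold of dimension at least $5$ with finite fundamental group is positive.}
\end{quote}

Existence results have mostly had to exclude manifolds that look homologically like tori. Following \cite{Ha2}, a closed oriented $n$-manifold $M$ is \emph{$p$-atoral} if
$$\langle c_1\cup\cdots\cup c_n,[M]\rangle=0\qquad\text{for all }\ell\geq1\text{ and all }c_1,\dots,c_n\in H^1(M;\Z/p^\ell).$$

Botvinnik and Rosenberg \cite{BR1,BR2} proved the conjecture for atoral orientable manifolds with elementary abelian fundamental group; a gap in the argument was repaired in \cite{Ha1}. Joachim \cite{Jo} dealt with the toral classes of elementary abelian $2$-groups. Problem 5.11 of \cite{BR1} asks about arbitrary abelian $p$-groups, and Hanke \cite{Ha2} solved it for odd $p$. Our first result supplies the remaining prime.

\begin{thm}\label{A}
Let $M$ be an oriented, totally non-spin manifold of dimension at least $5$ with finite abelian fundamental group. If $M$ is $p$-atoral for every prime $p$, then $M$ is positive.
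\end{thm}

At the prime $2$ we need much less than atorality; see Theorem \ref{core}. In particular it is enough that the dimension exceed the rank. This extends to a wider class of groups and manifolds.

\begin{thm}\label{B}
Let $M$ be a totally non-spin manifold of dimension $n\geq5$, whose fundamental group is finite with abelian Sylow subgroups. Suppose that the Sylow subgroups of odd order have rank less than $n$. Let the Sylow $2$-subgroup have $r$ cyclic factors, of which $r'$ have order at least $4$. Then $M$ is positive in each of these cases:
\begin{enumerate}
\item[i)] $M$ is orientable and $n>\min(r,r'+2)$;
\item[ii)] $M$ is not orientable and $n>r+1$.
\end{enumerate}
\end{thm}

So the conjecture holds in full for groups whose Sylow subgroups are abelian of rank at most $3$, and for orientable manifolds the rank may be $4$.

Our last result has no hypothesis on ranks or cup products. Recall that the Yamabe invariant of a closed manifold is the supremum, over all conformal classes, of the infimum of the normalized total scalar curvature. Botvinnik and Rosenberg \cite{BR1} proved it non-negative in dimensions at least $5$ when the fundamental group has odd order and abelian Sylow subgroups.

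\begin{thm}\label{C}
Let $M$ be a totally non-spin manifold of dimension at least $5$, whose fundamental group is finite with abelian Sylow subgroups. Then the Yamabe invariant of $M$ is non-negative.
\end{thm}

We do not decide whether the tori and Klein bottle classes left over by Theorems \ref{A} and \ref{B} have positive representatives. Nor do we treat spin manifolds, for which see \cite{BGS,Ma,BGR}.

\section{The structure and content of the paper}

The next section collects the theorems we quote and describes the method. Chapter 2 deals with oriented manifolds and abelian $2$-groups. Its main construction is in Section \ref{orb}. Chapter 3 deals with non-orientable manifolds and abelian $2$-groups. Chapter 4 combines the primes and proves the three theorems above.

\section{Our method}

Let $\pi$ be a finite group and $w:\pi\to\{\pm1\}$ a homomorphism. We write $\Omega_n(B\pi;w)$ for the bordism group of closed $n$-manifolds $N\to B\pi$ whose orientation cover is identified with the double cover given by $w$. For trivial $w$ this is oriented bordism, written $\Omega_n(B\pi)$.

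The classes of positive manifolds, which need not be connected, form a subgroup $\Omega_n^+(B\pi;w)$. Let $H_n^+(B\pi)\subset H_n(B\pi;\Z)$ be the image of $\Omega_n^+(B\pi)$. We call the elements of these subgroups positive too.

The bordism theorem goes back to \cite{GL}; see \cite{EF,St} for the general form.

\begin{thm}\label{bordism}
Let $M$ be totally non-spin of dimension $n\geq5$, with fundamental group $\pi$ and orientation character $w$. If a non-empty manifold $N\to B\pi$ represents the class of $M$ in $\Omega_n(B\pi;w)$, then $M$ is obtained from $N$ by surgeries of codimension at least $3$.
\end{thm}

For $n\geq5$, every class in $\Omega_n(B\pi)$ contains a totally non-spin manifold whose map to $B\pi$ is an isomorphism on fundamental groups. To find one, do surgery in dimensions $0$ and $1$, and take the connected sum with the non-trivial linear $S^{n-2}$-bundle over $S^2$. The next two results, which are stated in the literature for such manifolds, therefore apply to all bordism classes. The first is due to Stolz and Jung \cite[Theorem 4.11]{RS}, and the second to Hanke \cite[Theorem 1.1]{Ha2}.

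\begin{thm}\label{SJ}
For $n\geq5$, a class in $\Omega_n(B\pi)$ is positive if and only if its image in $H_n(B\pi;\Z)$ is positive.
\end{thm}

\begin{thm}\label{odd}
Let $P$ be a finite abelian $p$-group with $p$ odd, and let $n\geq5$. A class in $\Omega_n(BP)$ is positive if every product of $n$ elements of $H^1(BP;\Z/p^\ell)$ vanishes on it, for every $\ell$.
\end{thm}

The plan of the proof comes from Malhotra's thesis \cite{Ma} on the spin version of the conjecture. There the classes that do not come from lens spaces are realized by real projective bundles over projective spaces, and by lens space bundles over the circle. The twisting is chosen to cancel Stiefel-Whitney classes of the base, and the resulting fundamental classes are computed in mod $2$ homology.

We do the same, cancelling $w_1$ of the base by a reflection of the fibre. To reach cyclic factors of order greater than $2$, we allow the base to have cone points. The generic fibre is then a real projective space, and the exceptional fibres are lens spaces.

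We also use Toda brackets of positive manifolds, as in \cite{BR1,Ha2}, and lens spaces mapped diagonally into a product of cyclic groups, as in \cite{BG,Ha2}. These two constructions fail for certain brackets involving a circle. At odd primes Hanke gets round such brackets by using the constraints on classes represented by smooth manifolds. At the prime $2$ every class is so represented, and the brackets have to be realized.

\chapter{Abelian $2$-groups}

Throughout this chapter
$$G=Z_1\times\cdots\times Z_r,\qquad Z_i=\Z/m_i,\qquad 2\leq m_1\leq\cdots\leq m_r,$$
where the $m_i$ are powers of $2$. Homology is integral unless stated otherwise, and $\Z_2$ is the field with two elements.

\section{Preliminaries}

The space $B\Z/m$ has one cell $e_d$ in each dimension $d\geq0$, and
$$\partial e_{2k}=m\,e_{2k-1},\qquad \partial e_{2k-1}=0\qquad(k\geq1).$$
The cycle $e_{2k-1}$ is represented by the standard lens space $L^{2k-1}$, which is positive for $k\geq2$.

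Let $x$ be the non-zero class in $H^1(B\Z/m;\Z_2)$. Let $y$ be the mod $2$ Euler class of the character $1\mapsto e^{2\pi i/m}$. Then $xy^{k-1}$ and $y^k$ are dual to $e_{2k-1}$ and $e_{2k}$. A homomorphism $\Z/m'\to\Z/m$ with $1\mapsto d$ induces
\begin{equation}\label{pull}
x\mapsto d\,x,\qquad y\mapsto \frac{dm'}{m}\,y .
\end{equation}

We write $x_i,y_i$ for these classes on the factor $Z_i$. If $g\in G$ has order $m'$, then $L_g^{2k-1}$ denotes the lens space of $\Z/m'$, mapped to $BG$ by $1\mapsto g$.

Localized at $2$, the spectrum $MSO$ is a wedge of Eilenberg--Mac Lane spectra \cite{Wa}. The reduced groups $\widetilde\Omega_*(BG)$ and $\widetilde H_*(BG)$ are finite $2$-groups in each degree. So the map $\Omega_*(BG)\to H_*(BG)$ has an additive section $\sigma$. In particular every homology class is represented by a manifold. By Lemma \ref{shrink}, a cross product of two classes is then positive as soon as one of them is.

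\section{Homology calculations}

The chain complex of $BG$ is the tensor product of those of the factors. It splits as a sum of subcomplexes $C_I$, indexed by the subsets $I\subset\{1,\dots,r\}$. Here $C_I$ is spanned by the cells $e_{d_1}\otimes\cdots\otimes e_{d_r}$ with $d_i>0$ exactly for $i\in I$.

For $I$ non-empty put $m_I=\min_{i\in I}m_i$. The complex $C_I$ starts in degree $|I|$, where its homology is $\Z/m_I$. It is generated there by the \emph{coordinate torus} $T^I$, the product of the circles $e_1$ for $i\in I$.

Given a non-empty set $S$ of indices and integers $k_i\geq1$ for $i\in S$, put
$$E_S(k)=\bigotimes_{i\in S}e_{2k_i},\qquad \theta_S(k)=\frac1{m_S}\,\partial E_S(k).$$
Then $\theta_S(k)$ is a cycle of degree $2|k|-1$, where $|k|=\sum k_i$.

\begin{lem}\label{basis}
For $I$ non-empty, $H_*(C_I)$ is a free $\Z/m_I$-module with basis
\begin{equation}\label{gens}
\theta_S(k)\times\prod_{i\in I\setminus S}e_{2k_i-1},\qquad \min I\in S\subset I,\quad k_i\geq1 .
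\end{equation}
\end{lem}

\begin{proof}
Let $j=\min I$. Let $z$ run through the cells of the tensor product of the other factors of $C_I$. Their differential is divisible by $m_j$, so we write it as $m_j\delta$. The elements
$$e_{2k}\otimes z\qquad\text{and}\qquad \frac1{m_j}\partial(e_{2k}\otimes z)=e_{2k-1}\otimes z+e_{2k}\otimes\delta z\qquad(k\geq1)$$
form a basis of $C_I$. So $C_I$ is a sum of two-term complexes with differential $m_j$. Up to sign, the elements of the second kind are those in \eqref{gens}, with $S$ the set of places where the cell has even dimension.
\end{proof}

Our aim is to show that $\theta_S(k)$ is positive whenever $|k|\geq2$.

\section{Toda brackets}

The following construction is taken from \cite{BR1,Ha2}. We give the proof in the form we need.

\begin{lem}\label{toda}
Let $S$ be the disjoint union of non-empty sets $S'$ and $S''$. Let $k'$ and $k''$ be the corresponding parts of $k$, and suppose $|k'|,|k''|\geq2$. If $\theta_{S'}(k')$ and $\theta_{S''}(k'')$ are positive, then so is $\theta_S(k)$.
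\end{lem}

\begin{proof}
Put $m=m_S$, $u=E_{S'}(k')$ and $v=E_{S''}(k'')$. Write $\partial u=m\alpha$ and $\partial v=m\beta$. The cycles $\alpha$ and $\beta$ are multiples of $\theta_{S'}(k')$ and $\theta_{S''}(k'')$, so they are positive. Moreover
$$\theta_S(k)=\frac1m\partial(u\times v).$$

The degree of $\alpha$ is odd and at least $3$. The bordism class $\sigma[\alpha]$ is positive: in degrees at least $5$ this is Theorem \ref{SJ}, and in degree $3$ oriented bordism equals homology. It is also killed by $m$. So $\alpha$ is represented by a positive manifold $A$ such that the disjoint union of $m$ copies of $A$ bounds a manifold $U$ over $B(\prod_{S'}Z_i)$. In the same way $\beta$ is represented by a positive manifold $B$, and $m$ copies of $B$ bound a manifold $V$.

Glue $U\times B$ to $A\times V$ along the $m$ copies of $A\times B$. The result is a closed oriented manifold $N$, with fundamental cycle $\frac1m\partial([U]\times[V])$.

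Choose metrics $g_A,g_B$ of positive scalar curvature. Extend them to metrics $g_U,g_V$ that are products near the boundary. For small $\varepsilon$, both $g_U\oplus\varepsilon g_B$ and $\varepsilon g_A\oplus g_V$ have positive scalar curvature. Their boundary values are joined by a path of metrics $sg_A\oplus tg_B$, all of positive scalar curvature. Running through this path slowly gives positive scalar curvature on a cylinder \cite{GL}. Hence $N$ is positive.

Finally we compare $[N]$ with $\theta_S(k)$. If $[A]=\alpha+\partial z$, then $[U]=u+mz+u'$ for some cycle $u'$. The term $mz$ changes $\frac1m\partial(u\times v)$ by a boundary, and $u'$ changes it by $\pm u'\times\beta$. The same applies to $V$. So $[N]-\theta_S(k)$ is a sum of cross products, each with a positive factor.
\end{proof}

\section{Sphere bundles over orbifolds}\label{orb}

In this section $G=\Z/m\times\Z/m$, and $k\geq2$. Lemma \ref{toda} does not apply to $\theta(k,1)$. Lens spaces do not always help either. For instance, \eqref{pull} shows that $x_1y_1y_2+x_1y_2^2$ vanishes on every $5$-dimensional lens space over $BG$, while it is non-zero on $\theta(2,1)$. We begin with the smallest group, where a projective bundle of the kind used in \cite{Ma} gives the missing class.

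\begin{ex}\label{two} The case $m=2$.
\end{ex}

Let $\lambda$ be the tautological line bundle over $\RP^2$, and let
$$X=\RP(\lambda\oplus\R^{2k-1})\longrightarrow\RP^2 .$$
Write $u=w_1(\lambda)$, and let $t$ be the first Stiefel-Whitney class of the tautological line bundle of $X$. The base and the fibrewise tangent bundle each contribute $u$ to $w_1(X)$, so $X$ is orientable. It is positive by Lemma \ref{shrink}.

Map $X$ to $BG$ by $x_1\mapsto t$ and $x_2\mapsto u$. Then $y_2\mapsto u^2$, which is Poincar\'e dual to a fibre. The fibre is $L^{2k-1}_{(1,0)}$.

For larger $m$ we give the projective plane two cone points.

\begin{prop}\label{X}
For every $m=2^a\geq2$ and $k\geq2$ there is a positive oriented manifold $X^{2k+1}\to BG$ such that, for $j,l\geq1$ with $j+l=k+1$,
$$\langle x_1y_1^{j-1}y_2^{l},[X]\rangle=\begin{cases}1&\text{if }l=1,\\0&\text{otherwise.}\end{cases}$$
\end{prop}

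\begin{proof}
We claim that there is a positive oriented $X$ with
\begin{equation}\label{cap}
y_2\cap[X]=[L^{2k-1}_{(1,2)}]\qquad\text{in }H_{2k-1}(BG;\Z_2).
\end{equation}
This suffices, because by \eqref{pull} the classes $x_1,y_1,y_2$ restrict on $L_{(1,2)}$ to $x,y,0$. For $m=2$ the claim is Example \ref{two}, so assume $m\geq4$. Put $q=m/2$ and $\zeta=e^{2\pi i/m}$.

\medskip\noindent\emph{The manifold.}
The projective plane with two cone points of order $q$ is an orbifold with fundamental group
$$\Gamma=\langle h,g_1,g_2\mid h^2=g_1g_2,\ g_1^q=g_2^q=1\rangle .$$
It is the quotient of a plane $D$ by a proper cocompact isometric action of $\Gamma$; see \cite{Sc}. The plane is Euclidean for $q=2$ and hyperbolic for $q\geq4$. The element $h$ reverses orientation, and $g_i$ is a rotation through $2\pi/q$ about a point $p_i$. The points with non-trivial stabilizer form the two distinct orbits of $p_1$ and $p_2$, and the stabilizer of $p_i$ is $\langle g_i\rangle$.

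Now consider
$$\widehat\Gamma=\langle h,g_1,g_2,c\mid h^2=g_1g_2,\ g_1^q=g_2^q=c,\ c^2=1,\ c\text{ central}\rangle ,$$
which acts on $D$ through $\widehat\Gamma/\langle c\rangle=\Gamma$. Let $\rho$ be the reflection in a real hyperplane of $\C^k$. The following table defines homomorphisms $\tau:\widehat\Gamma\to O(2k)$ and $\phi:\widehat\Gamma\to G$, as one sees by substituting into the relations.
\begin{center}
\begin{tabular}{|c|c|c|c|c|}
\hline
&$h$&$g_1$&$g_2$&$c$\\
\hline
$\tau$&$\rho$&$\zeta$&$\zeta^{-1}$&$-1$\\
$\phi$&$(0,1)$&$(1,2)$&$(-1,0)$&$(q,0)$\\
\hline
\end{tabular}
\end{center}

Let $\widehat\Gamma$ act on $S^{2k-1}$ by $\tau$. An element that fixes a point of $D$ is conjugate into $\langle g_1\rangle$ or $\langle g_2\rangle$. These groups are cyclic of order $m$ and act freely on the sphere. Hence
$$X=(D\times S^{2k-1})/\widehat\Gamma$$
is a closed manifold, and it is positive by Lemma \ref{shrink}. It is orientable, since $h$ reverses the orientation of both factors and the other generators preserve both. We map it to $BG$ using $\phi$.

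\medskip\noindent\emph{Its homology class.}
The class $y_2$ pulls back to the mod $2$ Euler class of the flat complex line bundle with holonomy $\psi$, where
$$\psi(h)=\zeta,\qquad\psi(g_1)=\zeta^2,\qquad\psi(g_2)=\psi(c)=1 .$$
So a smooth function $f:D\to\C$ with $f(\gamma z)=\psi(\gamma)f(z)$ for all $\gamma\in\Gamma$ defines a section of this bundle.

Near $p_1$ choose a complex coordinate $z$ in which $g_1$ is multiplication by $\zeta^2$, and put $f=z$. Near $p_2$ put $f=1$. Away from the orbits of $p_1$ and $p_2$ the action of $\Gamma$ is free. So $f$ extends to an equivariant function on $D$ that is transverse to $0$. Its zeros are the orbit of $p_1$ and finitely many free orbits.

The zero set of the corresponding section of the line bundle on $X$ consists of the fibres over these orbits. The fibre over $p_1$ is $S^{2k-1}/\langle g_1\rangle=L_{(1,2)}^{2k-1}$. Each of the others is $S^{2k-1}/\langle c\rangle=L_{(q,0)}^{2k-1}$. This is a $q$-fold cover of $L_{(1,0)}^{2k-1}$ over $BG$, and $q$ is even, so its mod $2$ class is zero. This proves \eqref{cap}.
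\end{proof}

\section{Groups of rank two}

\begin{prop}\label{rank2}
If $r=2$, then $\theta(j,l)$ is positive for all $j,l\geq1$.
\end{prop}

\begin{proof}
Fix $K=j+l$, and put $H=H_{2K-1}(BG)$. By Lemma \ref{basis}, $H$ has a basis consisting of one lens space for each factor, both positive, and the classes
$$\theta(j,K-j)=e_{2j-1}\otimes e_{2K-2j}+\frac{m_2}{m_1}\,e_{2j}\otimes e_{2K-2j-1},\qquad1\leq j\leq K-1 .$$
Define $\nu:H\to\Z_2^{K-1}$ by
$$\nu(\xi)_j=\langle x_1y_1^{j-1}y_2^{K-j},\xi\rangle .$$
It kills the two lens spaces and sends $\theta(j,K-j)$ to the $j$th unit vector $\epsilon_j$. So $\ker\nu\subset 2H+H^+$, where $H^+=H^+_{2K-1}(BG)$. If $\nu(H^+)$ is everything, then $H=2H+H^+$. Since $H$ is a finite $2$-group, this gives $H=H^+$.

By Lemma \ref{toda}, $\nu(H^+)$ contains $\epsilon_j$ for $2\leq j\leq K-2$. By \eqref{pull},
$$\nu\big(L^{2K-1}_{(1,m_2/m_1)}\big)=\epsilon_1+\cdots+\epsilon_{K-1}.$$
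This settles $K=2$. For $K\geq3$ it remains to find one of $\epsilon_1$ and $\epsilon_{K-1}$.

If $m_1<m_2$, then $x_1,y_1,y_2$ restrict on $L^{2K-1}_{(1,1)}$ to $x,0,y$, so this lens space gives $\epsilon_1$. If $m_1=m_2$, then Proposition \ref{X} with $k=K-1$ gives $\epsilon_{K-1}$.
\end{proof}

\section{Groups of arbitrary rank}

\begin{prop}\label{theta}
The class $\theta_S(k)$ is positive whenever $|k|\geq2$.
\end{prop}

\begin{proof}
We use induction on $|S|$. For $|S|=1$ the class is a lens space, and for $|S|=2$ we have Proposition \ref{rank2}.

Suppose $|S|\geq3$ and $|k|\geq4$. If some $k_i\geq2$, take $S'=\{i\}$. Otherwise $|S|\geq4$, and we take any $S'$ with two elements. In both cases Lemma \ref{toda} applies, by the inductive hypothesis.

The only remaining case is $k=(1,1,1)$, and we may assume $r=3$. Every basis element \eqref{gens} of $H_5(BG)$ other than $\theta(1,1,1)$ has $|S|\leq2$. It is not a product of circles, since $5>3$. So it has a positive factor and is positive.

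The class $x_1y_2y_3$ is dual to $e_1\otimes e_2\otimes e_2$. It is non-zero on $\theta(1,1,1)$ and zero on the other basis elements. By \eqref{pull} it is also non-zero on
$$L^5_{(1,\,m_2/m_1,\,m_3/m_1)} .$$
So an odd multiple of $\theta(1,1,1)$ is positive, and hence so is $\theta(1,1,1)$.
\end{proof}

For $|I|=n$, let $\xi_I\in H^n(BG;\Z/m_I)$ be the product, over $i\in I$, of the degree one classes given by $G\to Z_i\to\Z/m_I$.

\begin{thm}\label{core}
Let $n\geq1$.
\begin{enumerate}
\item[i)] The summands $H_n(C_I)$ with $|I|<n$ are positive. So $H_n(BG)$ is generated by $H_n^+(BG)$ and the coordinate tori $T^I$ with $|I|=n$.
\item[ii)] The torus $T^I$ is positive if $m_i=2$ for at least three $i\in I$.
\item[iii)] A class in $H_n(BG)$ is positive if $\xi_I$ vanishes on it for every $n$-element set $I$ containing at most two indices with $m_i=2$.
\end{enumerate}
\end{thm}

\begin{proof}
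i) A basis element \eqref{gens} of degree greater than $|I|$ has a factor of degree at least $3$. This factor is a lens space or a class $\theta_S(k)$ with $|k|\geq2$, so it is positive.

ii) It is enough to treat $G=(\Z/2)^3$, where the result is already in \cite{Jo}. The class $x_1x_2x_3$ is non-zero on the diagonal $\RP^3$. So the class of this $\RP^3$ is the torus plus elements of the summands in i).

iii) The class $\xi_I$ is a cross product of reduced classes, so it vanishes on $C_J$ for $J\neq I$. It maps $H_n(C_I)$ isomorphically to $\Z/m_I$. So a class as in the statement lies in the sum of the summands covered by i) and ii).
\end{proof}

\chapter{Non-orientable manifolds}

In this chapter $G$ is a finite abelian $2$-group of rank $r$, and $w:G\to\{\pm1\}$ is non-trivial. We work directly in bordism, and do not use Theorem \ref{SJ}.

\section{Preliminaries}

We may choose generators $g_i$ of cyclic factors $Z_i$ so that $w(g_1)=-1$ and $w(g_i)=1$ for $i\geq2$. Indeed, start from any decomposition. Let $g_1$ have the least order among the generators on which $w$ is non-trivial, and add $g_1$ to each of the other such generators. The factors are no longer ordered by size. Let $c_i$ be the element of order $2$ in $Z_i$.

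Addition in $G$ makes $\Omega_*(BG;w)$ into a ring. It does the same for the unoriented bordism $\mathfrak N_*(BG)$ and for $A=H_*(BG;\Z_2)$.

The ring $A$ has the basis $e_d=e^{(1)}_{d_1}\cdots e^{(r)}_{d_r}$. Let $a=e^{(1)}_1$ be the class of the circle $g_1$. Then
$$a\,e^{(1)}_{2k}=e^{(1)}_{2k+1},\qquad a\,e^{(1)}_{2k+1}=0 .$$
So $A$ is free over $\Z_2[a]/a^2$, and the ring $\overline A=A/aA$ has as basis the $e_d$ with $d_1$ even. Taking mod $2$ fundamental classes gives a ring homomorphism $\Omega_*(BG;w)\to\overline A$.

\section{Projective bundles over the circle}

Let $c\in G$ have order $2$, and let $c_*:H_*(\RP^\infty;\Z_2)\to A$ be the induced map. By \eqref{pull}, $(c_i)_*e_d=e^{(i)}_d$ for $d$ even. For $d$ odd it is either $e^{(i)}_d$ or $0$.

\begin{lem}\label{K}
For $k\geq1$ there is a manifold $K^{2k}(c)$, defining an element of $\Omega_{2k}(BG;w)$, whose class in $\overline A$ is $c_*e_{2k}$. It is positive for $k\geq2$. For $k=1$ it is a Klein bottle or $\RP^2$.
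\end{lem}

\begin{proof}
If $w(c)=-1$, take $\RP^{2k}$. Otherwise let $\mu$ be the M\"obius line bundle over $S^1$, and put
$$K^{2k}(c)=\RP(\mu\oplus\R^{2k-1})\longrightarrow S^1 .$$
This is the mapping torus of a reflection of $\RP^{2k-1}$. So it is a Klein bottle for $k=1$, and is positive for $k\geq2$ by Lemma \ref{shrink}.

The tautological line bundle and the projection give a map to $\RP^\infty\times S^1$. We follow it by the map to $BG$ given by $c$ and $g_1$. Let $t$ and $u$ be the degree one classes from the two factors. Then $w_1(K^{2k}(c))=u$, which is the pullback of $w$, as required.

The projective bundle formula gives $t^{2k}=t^{2k-1}u\neq0$. So the fundamental class maps to $c_*e_{2k}+a\,c_*e_{2k-1}$ in $A$.
\end{proof}

\begin{prop}\label{lifts}
Each basis element $e_d$ of $\overline A$ is the image of a manifold $N_d$ in $\Omega_*(BG;w)$ that is either positive, or flat of dimension at most $r+1$.
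\end{prop}

\begin{proof}
The element $e_d$ is represented by the product of the manifolds $K^{d_i}(c_i)$ for even $d_i>0$ and the lens spaces $L^{d_i}_{g_i}$ for odd $d_i$. The latter occur only for $i\geq2$, where $w(g_i)=1$. If some $d_i\geq3$, this product is positive.

Suppose that $d_i=d_j=2$ with $i\neq j$. The class of the positive manifold $K^4(c_i+c_j)$ in $\overline A$ is
$$(c_i+c_j)_*e_4=\sum_{s=0}^4(c_i)_*e_s\cdot(c_j)_*e_{4-s}.$$
The middle term is $e^{(i)}_2e^{(j)}_2$. Each other term is either zero in $\overline A$ or a basis element with an entry at least $3$. So $e^{(i)}_2e^{(j)}_2$ is represented by a positive manifold, and hence so is $e_d$.

In the remaining cases at most one entry is $2$ and the others are at most $1$. Our product then consists of at most $r-1$ circles and at most one Klein bottle or $\RP^2$. It is positive if $\RP^2$ occurs, and otherwise flat of dimension at most $r+1$.
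\end{proof}

\section{Bordism calculations}

Let $\mathfrak W_*\subset\mathfrak N_*$ consist of the classes of manifolds whose $w_1$ is the reduction of an integral class. We use three results from Wall's paper \cite{Wa}.
\begin{enumerate}
\item[1)] $\Omega_j^{SO}\cong\Z^{f_j}\oplus\Z_2^{t_j}$ for some $f_j$ and $t_j$.
\item[2)] There is an exact sequence $\Omega_j^{SO}\xrightarrow{2}\Omega_j^{SO}\to\mathfrak W_j\to\Omega_{j-1}^{SO}\xrightarrow{2}\Omega_{j-1}^{SO}$. Hence $\dim\mathfrak W_j=f_j+t_j+t_{j-1}$.
\item[3)] $\mathfrak W_*$ is a polynomial algebra. As generators one may take complex projective spaces, Dold manifolds, and mapping tori of reflections of Dold manifolds, each with an integral lift of $w_1$.
\end{enumerate}
The generators in 3) are isometric quotients of $\CP^b$, of $S^l\times\CP^b$ and of $\R\times S^l\times\CP^b$ respectively, with $b\geq2$. So they are positive.

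Let $P_\alpha$ run through the monomials in these generators. The integral lift of $w_1$ gives a map $P_\alpha\to S^1$, which we compose with the circle $g_1$ in $BG$. This makes $P_\alpha$ an element of $\Omega_*(BG;w)$.

\begin{thm}\label{nonor}
The products $P_\alpha\times N_d$ generate $\Omega_*(BG;w)$. Hence $\Omega_n(BG;w)$ is generated by positive manifolds and flat manifolds, and for $n>r+1$ by positive manifolds alone.
\end{thm}

\begin{proof}
Let $b_n$ be the dimension of the degree $n$ part of $\mathfrak W_*\otimes\overline A$, which is the number of these products in dimension $n$. We show that they generate a subgroup of order at least $2^{b_n}$, and that the whole group has order at most $2^{b_n}$.

For the lower bound we map to $\mathfrak N_*(BG)$. Any family of manifolds whose fundamental classes form a basis of $A$ is a basis of this $\mathfrak N_*$-module \cite{CF}. So the $N_d$ and the $a\cdot N_d$ form a basis, where $a$ now denotes the circle itself.

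Since $\mathfrak N_*(S^1)$ is free on a point and the circle, the class of $P_\alpha\to BG$ is $[P_\alpha]+[P'_\alpha]\,a$ for some $[P'_\alpha]\in\mathfrak N_*$. Therefore $P_\alpha\times N_d$ has class
$$[P_\alpha]\,N_d+[P'_\alpha]\,a\cdot N_d .$$
The $[P_\alpha]$ are linearly independent in $\mathfrak N_*$, so these classes are linearly independent over $\Z_2$.

For the upper bound we use the Atiyah--Hirzebruch spectral sequence, with
$$E^2_{i,j}=H_i(BG;\Omega^{SO}_j\otimes\Z^w).$$
With coefficients $\Z^w$, the chain complex of $BZ_1$ has $\partial e_{2k+1}=\pm2e_{2k}$ and $\partial e_{2k}=0$. Hence
$$H_i(BG;\Z^w)\cong\bigoplus_{k\geq0}H_{i-2k}\big(B(Z_2\times\cdots\times Z_r);\Z_2\big)\cong\overline A_i .$$
Here $Z_2$ is the second cyclic factor. We also have $\dim A_i=\dim\overline A_i+\dim\overline A_{i-1}$. By 1) and 2), the terms of total degree $n$ have order $2$ to the power
$$\sum_{i+j=n}\big(f_j\dim\overline A_i+t_j\dim\overline A_i+t_j\dim\overline A_{i-1}\big)=\sum_{i+j=n}\dim\mathfrak W_j\cdot\dim\overline A_i=b_n .$$

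So the products generate. Those with $\dim P_\alpha>0$ are positive by Lemma \ref{shrink}, and the others are described by Proposition \ref{lifts}.
\end{proof}

\chapter{Groups with abelian Sylow subgroups}

\section{Reduction to Sylow subgroups}

The following transfer argument is standard; compare \cite{KS}.

\begin{lem}\label{sylow}
For a finite group $\pi$, the group $\Omega_n(B\pi;w)$ is generated by the images of $\Omega_n(BP;w|_P)$, where $P$ runs through the Sylow $p$-subgroups for all primes $p$.
\end{lem}

\begin{proof}
The composite of the transfer to $P$ with the map induced by inclusion is an endomorphism of $\Omega_*(B\pi;w)$. It acts on the $E^2$ page of the Atiyah--Hirzebruch spectral sequence as multiplication by the index of $P$. So it is an isomorphism after localizing at $p$. The quotient of $\Omega_n(B\pi;w)$ by the stated images therefore vanishes at every prime.
\end{proof}

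\begin{prop}\label{final}
Let $\pi$ be a finite group with abelian Sylow subgroups, and let $n\geq5$. Then $\Omega_n(B\pi;w)$ is generated by positive manifolds and flat manifolds. Under the hypotheses on ranks in Theorem \ref{B}, it is generated by positive manifolds.
\end{prop}

\begin{proof}
By Lemma \ref{sylow} it is enough to treat each Sylow $p$-subgroup $P$.

Let $p$ be odd, so that $w|_P$ is trivial. The splitting of the chain complex into the $C_I$ holds for $P$ as well. Given a bordism class, we can subtract coordinate tori so that its homology class lies in the summands with $|I|<n$. No tori are needed if $P$ has rank less than $n$.

Each of these summands comes from a subgroup of rank less than $n$. On such a subgroup every product of $n$ classes in $H^1(-;\Z/p^\ell)$ vanishes, because degree one classes square to zero for odd $p$. So Theorem \ref{odd} shows that the remaining class is positive.

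Let $p=2$ and let $w$ be trivial. By Theorems \ref{core} and \ref{SJ}, every bordism class is positive after subtracting coordinate tori. If $n>r$ there are no such tori. If $n>r'+2$, each of them involves at least three factors of order $2$, and is positive by Theorem \ref{core} ii).

Finally let $p=2$ and let $w$ be non-trivial. Then $w|_P$ is non-trivial, because $P$ has odd index, and Theorem \ref{nonor} applies.
\end{proof}

\section{Proofs of the main theorems}

\begin{proof}[Proof of Theorem \ref{A}]
Write $\pi=\pi_1(M)$ as the product of its Sylow subgroups $P_p$. The class of $M$ in $H_n(B\pi)$ is the sum of the classes $h_p$ of the composites $M\to B\pi\to BP_p$.

Since $M$ is $p$-atoral, all $n$-fold products of classes in $H^1(BP_p;\Z/p^\ell)$ vanish on $h_p$. For odd $p$ it follows from Theorem \ref{odd} that $h_p$ is positive. For $p=2$ it follows from Theorem \ref{core} iii). So the homology class of $M$ is positive, and Theorems \ref{SJ}, \ref{bordism} and \ref{surgery} show that $M$ is positive.
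\end{proof}

\begin{proof}[Proof of Theorem \ref{B}]
By Proposition \ref{final}, $M$ is bordant over $B\pi$ to a positive manifold. Now apply Theorems \ref{bordism} and \ref{surgery}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{C}]
By Proposition \ref{final}, $M$ is bordant over $B\pi$ to a disjoint union $N$ of positive manifolds and flat manifolds. Every component of $N$ has non-negative Yamabe invariant. By Theorem \ref{bordism}, $M$ is obtained from $N$ by surgeries of codimension at least $3$. Petean and Yun \cite{PY} proved that such surgeries, including connected sums, preserve non-negativity of the Yamabe invariant.
\end{proof}

\begin{thebibliography}{99}
\bibitem{BGR} N. B\'arcenas, L. E. Garc\'ia-Hern\'andez and R. Reinauer, \emph{The Gromov-Lawson-Rosenberg conjecture for $\Z/4\times\Z/4$}, arXiv:2408.07895.
\bibitem{BG} B. Botvinnik and P. Gilkey, \emph{The eta invariant and the Gromov-Lawson conjecture for elementary abelian groups of odd order}, Topology Appl. 80 (1997).
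\bibitem{BGS} B. Botvinnik, P. Gilkey and S. Stolz, \emph{The Gromov-Lawson-Rosenberg conjecture for groups with periodic cohomology}, J. Differential Geom. 46 (1997).
\bibitem{BR1} B. Botvinnik and J. Rosenberg, \emph{The Yamabe invariant for non-simply connected manifolds}, J. Differential Geom. 62 (2002), 175--208.
\bibitem{BR2} B. Botvinnik and J. Rosenberg, \emph{Positive scalar curvature for manifolds with elementary abelian fundamental group}, Proc. Amer. Math. Soc. 133 (2005).
\bibitem{CF} P. E. Conner and E. E. Floyd, \emph{Differentiable periodic maps}, Springer, 1964.
\bibitem{EF} J. Ebert and G. Frenck, \emph{The Gromov-Lawson-Chernysh surgery theorem}, Bol. Soc. Mat. Mex. 27 (2021).
\bibitem{GL} M. Gromov and H. B. Lawson, \emph{The classification of simply connected manifolds of positive scalar curvature}, Ann. of Math. 111 (1980).
\bibitem{Ha1} B. Hanke, \emph{Bordism of elementary abelian groups via inessential Brown-Peterson homology}, J. Topol. 9 (2016); arXiv:1503.04563.
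\bibitem{Ha2} B. Hanke, \emph{Positive scalar curvature on manifolds with odd order abelian fundamental groups}, Geom. Topol. 25 (2021); arXiv:1908.00944.
\bibitem{Jo} M. Joachim, \emph{Toral classes and the Gromov-Lawson-Rosenberg conjecture for elementary abelian $2$-groups}, Arch. Math. 83 (2004).
\bibitem{KS} S. Kwasik and R. Schultz, \emph{Positive scalar curvature and periodic fundamental groups}, Comment. Math. Helv. 65 (1990).
\bibitem{Ma} A. Malhotra, \emph{The Gromov-Lawson-Rosenberg conjecture for some finite groups}, PhD thesis, University of Sheffield, 2011; arXiv:1305.0455.
\bibitem{PY} J. Petean and G. Yun, \emph{Surgery and the Yamabe invariant}, Geom. Funct. Anal. 9 (1999).
\bibitem{RS} J. Rosenberg and S. Stolz, \emph{Metrics of positive scalar curvature and connections with surgery}, in: Surveys on surgery theory, Vol. 2, Ann. of Math. Stud. 149, 2001.
\bibitem{SY} R. Schoen and S.-T. Yau, \emph{On the structure of manifolds with positive scalar curvature}, Manuscripta Math. 28 (1979).
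\bibitem{Sc} P. Scott, \emph{The geometries of $3$-manifolds}, Bull. London Math. Soc. 15 (1983).
\bibitem{St} S. Stolz, \emph{Positive scalar curvature -- constructions and obstructions}, arXiv:2202.05904.
\bibitem{Wa} C. T. C. Wall, \emph{Determination of the cobordism ring}, Ann. of Math. 72 (1960).
\end{thebibliography}

\end{document}
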